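\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\supp}{supp}

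\title[Albanese dimension and irregular Calabi--Yau categories]{Derived invariance of the Albanese dimension and irregular Calabi--Yau categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ and $Y$ be derived equivalent smooth complex projective varieties. We show that their Albanese images are \'etale covers of one variety, and that the general fibres of their Albanese maps have the same number of components. Hence the Albanese dimension is a derived invariant, which Lombardi had proved in nonnegative Kodaira dimension. We also show that the theory of the irregularity does not extend to Calabi--Yau categories. Using twisted sectors of matrix factorizations, we construct in every dimension at least three a Calabi--Yau category whose first Hochschild cohomology has odd dimension. Such a category has no Hodge diamond.
\end{abstract}

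\maketitle

\section{Introduction}
Let $X$ be a smooth complex projective variety of irregularity $q(X)$, with Albanese map
$$a_X\colon X\longrightarrow \Alb(X).$$
The number $\dim a_X(X)$ is the \emph{Albanese dimension} of $X$. The map $a_X$ is built from $\Pic^0(X)$, while the derived category $D^b(X)$ only sees the larger group $\Aut^0(X)\times\Pic^0(X)$, whose Lie algebra is
$$\HH^1(X)=H^0(X,T_X)\oplus H^1(X,\cO_X).$$
An equivalence can mix the two summands, as the Fourier transform on an abelian variety does. So it is not clear how much of $a_X$ is determined by $D^b(X)$. We first review three approaches to this problem.

\subsection{Autoequivalences and the group theoretical approach}
Rouquier \cite{Rou11} proved that the algebraic group $\Aut^0(X)\times\Pic^0(X)$ is a derived invariant. Popa and Schnell \cite{PS11} combined this with the theory of actions of nonaffine groups. They proved that derived equivalent varieties have isogenous Albanese varieties, and in particular the same irregularity.

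\subsection{Twisted Hochschild homology and the cohomological approach}
Lombardi \cite{Lom14} studied Hochschild homology twisted by elements of Rouquier's group, and deduced the invariance of several cohomological support loci. By comparing these loci with the Iitaka fibration, he proved that the Albanese dimension is a derived invariant if $\kappa(X)\geq 0$, and he also settled the case $\dim X\leq 3$ \cite[Theorem 1.6]{Lom14}. For varieties of maximal Albanese dimension, Caucci and Pareschi \cite{CP19} proved the invariance of all $h^{0,j}$. For recent progress on the invariance of Hodge numbers, see \cite{Abu26a,Abu26b}. The Albanese dimension is governed by the wedge product of one-forms, so those results do not give its invariance.

\subsection{Equivalences over a base and the relative approach}
Caucci, Lombardi and Pareschi \cite{CLP23} considered the \emph{Rouquier-stable} line bundles, that is, those which a given equivalence carries to line bundles. They define a quotient of $\Alb(X)$ over which the equivalence behaves like a relative one; see also the work of Lieblich and Olsson \cite{LO22}. This leads to the invariance of relative canonical rings \cite{CLP23} and of irregular fibrations over varieties of general type \cite{CL22}.

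\subsection{Two questions}
Lombardi's theorem leaves the following question open for varieties of negative Kodaira dimension.

\begin{ques}\label{q_albanese}
Is the Albanese dimension a derived invariant?
\end{ques}

One can also ask whether the irregularity makes sense for categories which do not come from a variety. By a \emph{Calabi--Yau category of dimension $d$} we mean an admissible subcategory $\cA$ of the derived category of a smooth projective variety whose Serre functor is $[d]$, as in \cite{Kuz19}. It is \emph{connected} if $\HH^0(\cA)=\bC$ and $\HH^{<0}(\cA)=0$. If $X$ has trivial canonical bundle, then $\dim\HH^1(X)=2q(X)$. So the natural candidate for the irregularity of $\cA$ is $\frac12\dim\HH^1(\cA)$.

This is part of the problem of attaching Hodge numbers to $\cA$, which was taken up for $d=3$ by Abuaf \cite{Abu18}. We say that $\cA$ \emph{has a Hodge diamond} if there are integers $h^{p,q}\geq0$, for $0\leq p,q\leq d$, such that
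\begin{equation}\label{eq_diamond}
h^{p,q}=h^{q,p}=h^{d-p,d-q},\qquad \dim\HH_k(\cA)=\sum_{q-p=k}h^{p,q}.
\end{equation}

\begin{ques}\label{q_cy}
Is $\dim \HH^1(\cA)$ even for every connected Calabi--Yau category $\cA$? Does every such category have a Hodge diamond?
\end{ques}

\subsection{Main Results}
We answer Question~\ref{q_albanese} positively, in a stronger form.

\begin{thm}\label{thm_albanese}
Let $X$ and $Y$ be smooth complex projective varieties with $D^b(X)\simeq D^b(Y)$.
\begin{enumerate}
\item There are an abelian variety $Q$, a subvariety $V\subset Q$ and isogenies
$$\psi_X\colon\Alb(X)\to Q,\qquad \psi_Y\colon\Alb(Y)\to Q$$
such that, after composing $a_Y$ with a translation,
$$a_X(X)=\psi_X^{-1}(V),\qquad a_Y(Y)=\psi_Y^{-1}(V).$$
\item The general fibres of $X\to a_X(X)$ and of $Y\to a_Y(Y)$ have the same number of connected components.
\end{enumerate}
\end{thm}

The isogenies cannot be replaced by isomorphisms, as an abelian variety and its dual show.

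\begin{cor}\label{cor_albanese}
The following are derived invariants of a smooth complex projective variety $X$:
\begin{enumerate}
\item the Albanese dimension, and the degree of $X\to a_X(X)$ when this map is generically finite;
\item the graded subalgebra of $H^*(X,\bQ)$ generated by $H^1(X,\bQ)$, with its Hodge structure;
\item the rational Malcev completion of $\pi_1(X)$.
\end{enumerate}
\end{cor}

Both parts of Question~\ref{q_cy} have a negative answer.

\begin{thm}\label{thm_cy}
For every $d\geq3$ and every $m$ with $0\leq m\leq 2d-2$, there is a connected Calabi--Yau category $\cA$ of dimension $d$ with $\dim\HH^1(\cA)=m$.
\end{thm}

\begin{cor}\label{cor_cy}
For every $d\geq 3$ there is a connected Calabi--Yau category of dimension $d$ which has no Hodge diamond, and whose Hochschild cohomology is not the cohomology of any compact K\"ahler manifold.
\end{cor}

The basic examples are summands of equivariant Kuznetsov components of the Fermat cubic sevenfold. They have $d=3$ and $m=1,3,4$, and all of $\HH^1$ comes from twisted sectors. Ordinarily the sectors of $g$ and $g^{-1}$ contribute equally. We separate them by passing to a central extension of the group. This mechanism is known in physics as discrete torsion \cite{Vaf86,IV90,KS95}. The values $1,3,4$ are those which correspond in physics to the asymmetric orbifolds with $N=3,5,6$ supersymmetry \cite{NSV87,FK89}. No statement from physics is used in the proofs.

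\subsection{Organization of the paper}
Section~\ref{sec_prelim} collects the results on Fourier--Mukai kernels and matrix factorizations that we use. In Section~\ref{sec_albanese} we prove Theorem~\ref{thm_albanese} and Corollary~\ref{cor_albanese}. In Section~\ref{sec_cy} we attach Calabi--Yau categories to ternary codes, compute their Hochschild cohomology, and prove Theorem~\ref{thm_cy} and Corollary~\ref{cor_cy}. We work over $\bC$ throughout.

\section{Kernels and equivariant matrix factorizations}\label{sec_prelim}

\subsection{Fourier--Mukai kernels}
Let $\Phi\colon D^b(X)\to D^b(Y)$ be an equivalence, with $X$ and $Y$ smooth and projective. By Orlov's theorem it has a kernel $\cE\in D^b(X\times Y)$, unique up to isomorphism. Put $Z=\Supp\cE$, and let $p_X,p_Y$ be the projections of $X\times Y$.

\begin{lem}[{\cite[Lemmas 3.29, 6.4 and 6.11]{Huy06}}]\label{lem_support}
The fibre of $Z\to X$ over a closed point $x$ is $\Supp\Phi(\cO_x)$. Both $Z\to X$ and $Z\to Y$ are surjective with connected fibres.
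\end{lem}

The kernel of $\Phi^{-1}$ is a twist and shift of $\cE^\vee$, so it also has support $Z$. Thus the roles of $X$ and $Y$ are symmetric.

For $(g,\alpha)\in\Aut^0(X)\times\Pic^0(X)$, let $T_{(g,\alpha)}$ be the autoequivalence $g_*(\alpha\otimes-)$.

\begin{thm}[{\cite[Th\'eor\`eme 4.18]{Rou11}}, see also {\cite[Section 3]{PS11}}]\label{thm_rouquier}
There is an isomorphism of algebraic groups
$$\varphi\colon\Aut^0(X)\times\Pic^0(X)\longrightarrow\Aut^0(Y)\times\Pic^0(Y)$$
such that $\Phi\circ T_\gamma\cong T_{\varphi(\gamma)}\circ\Phi$ for all $\gamma$.
\end{thm}

By uniqueness of kernels,
\begin{equation}\label{eq_stable}
\varphi(1,\alpha)=(1,\beta)\quad\Longrightarrow\quad p_X^*\alpha\otimes\cE\cong p_Y^*\beta\otimes\cE.
\end{equation}

\begin{thm}[Nishi--Matsumura {\cite{Mat63}}, see also {\cite{Bri10}}]\label{thm_nm}
There is a homomorphism $\tau_X\colon\Aut^0(X)\to\Alb(X)$ with affine kernel such that $a_X(gx)=a_X(x)+\tau_X(g)$. In particular, $\tau_X$ has finite kernel on every abelian subvariety of $\Aut^0(X)$.
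\end{thm}

\subsection{Matrix factorizations}
Let $\Gamma$ be a finite group acting linearly, but perhaps not faithfully, on $\bA^n$, where $n>3$. Let $f$ be a $\Gamma$-invariant cubic form defining a smooth hypersurface $X_f\subset\mathbb{P}^{n-1}$. Let $G=\bC^*\times\Gamma$, where $\bC^*$ acts by scaling. Then $f$ is semi-invariant for the character $\chi(\lambda,\gamma)=\lambda^3$. We write $\MF(G,f)$ for the dg category of $G$-equivariant matrix factorizations of $f$ of finite rank. On this category, the twist by $\chi$ is the shift $[2]$.

\begin{prop}\label{prop_geometric}
The category $\MF(G,f)$ is an admissible subcategory of the derived category of a smooth projective variety. Its Serre functor is $-\otimes\omega_{\bA^n}[n]$, where $\omega_{\bA^n}$ has its natural $G$-linearization.
\end{prop}

\begin{proof}
The category $\MF(G,f)$ is the graded singularity category of the skew group algebra $(\bC[x_1,\dots,x_n]/(f))\rtimes\Gamma$. This algebra is Gorenstein with parameter $n-3>0$, and it is semisimple in degree zero. Orlov's theorem \cite{Orl09}, extended to such algebras in \cite{BS15}, exhibits the singularity category as a semiorthogonal component of $D^b([X_f/\Gamma])$. Its embedding is made of inclusions and Verdier quotients, so it is compatible with the dg enhancements. By \cite{BLS16}, the derived category of a smooth proper Deligne--Mumford stack over $\bC$ is admissible in that of a smooth projective variety. The formula for the Serre functor is \cite[Theorem 1.2]{FK18}.
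\end{proof}

For $g\in\ker\chi$, let $f_g$ be the restriction of $f$ to the fixed subspace $(\bA^n)^g$. Let $r_g$ be the codimension of this subspace, and let $N_g$ be its normal space.

\begin{thm}[{\cite[Theorems 1.2 and 5.39]{BFK14}}]\label{thm_bfk}
There is an isomorphism
$$\HH^t(\MF(G,f))\cong\Bigl(\bigoplus_{\substack{g\in\ker\chi,\ u\in\mathbb{Z}\\ t=r_g+2u}}\bigl(\Jac(f_g)\otimes\det N_g\bigr)(u\chi)\Bigr)^G,$$
where $G$ permutes the summands by conjugation.
\end{thm}

Here the invariants of the twist by $u\chi$ are the vectors which transform under $G$ like $f^u$. The formula in \cite{BFK14} involves the Koszul cohomology of the partial derivatives of $f_g$. These form a regular sequence in our case, so only the Jacobian ring remains.

\section{The Albanese map of a Fourier--Mukai partner}\label{sec_albanese}
We keep the notation $\Phi$, $\cE$, $Z$, $\varphi$. Let
$$u_Y\colon\Pic^0(X)\to\Aut^0(Y),\qquad u_X\colon\Pic^0(Y)\to\Aut^0(X)$$
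be the first components of $\varphi(1,-)$ and $\varphi^{-1}(1,-)$. Their images
$$A_Y\subset\Aut^0(Y),\qquad A_X\subset\Aut^0(X)$$
are abelian varieties. The isomorphism $\varphi$ identifies $\ker u_Y$ with $\ker u_X$. Hence it identifies their identity components, which we denote by $P_X\subset\Pic^0(X)$ and $P_Y\subset\Pic^0(Y)$.

Let $B$ be the dual abelian variety of $P_X\cong P_Y$. Dualizing the two inclusions gives surjections
$$r_X\colon\Alb(X)\to B,\qquad r_Y\colon\Alb(Y)\to B.$$
Their kernels $K_X$ and $K_Y$ are connected, being the duals of $\Pic^0(X)/P_X$ and $\Pic^0(Y)/P_Y$. Put $\pi_X=r_X\circ a_X$ and $\pi_Y=r_Y\circ a_Y$. By construction,
\begin{equation}\label{eq_base}
\varphi(1,\pi_X^*\xi)=(1,\pi_Y^*\xi)\qquad\text{for all }\xi\in\Pic^0(B).
\end{equation}

Statements of the following kind are the basis of \cite{CLP23,LO22}. We include a short proof.

\begin{lem}\label{lem_base}
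After composing $a_Y$ with a translation, we have $\pi_X(x)=\pi_Y(y)$ for all $(x,y)\in Z$. In particular, $\pi_X$ and $\pi_Y$ have the same image $W\subset B$.
\end{lem}

\begin{proof}
Let $\delta=\pi_X\circ p_X-\pi_Y\circ p_Y\colon X\times Y\to B$. By \eqref{eq_stable} and \eqref{eq_base}, we have $\delta^*\xi\otimes\cE\cong\cE$ for every $\xi\in\Pic^0(B)$.

Let $c\colon C\to X\times Y$ be a morphism from a smooth connected projective curve, with image in $Z$. The complex $Lc^*\cE$ is supported on all of $C$, so one of its cohomology sheaves $\mathcal{H}$ has rank $\rho>0$. Taking determinants in $(\delta c)^*\xi\otimes\mathcal{H}\cong\mathcal{H}$ shows that $(\delta c)^*\xi^{\rho}$ is trivial. Since $\Pic^0(B)$ is divisible, $(\delta c)^*$ vanishes on $\Pic^0(B)$. Therefore $\delta c$ is constant.

By Lemma~\ref{lem_support} the projective set $Z$ is connected, so any two of its points are joined by a chain of curves. Thus $\delta$ is constant on $Z$. As $r_Y$ is surjective, a translation of $a_Y$ makes this constant zero. The last assertion holds because $Z$ surjects onto $X$ and $Y$.
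\end{proof}

We fix this normalization. The next lemma shows that all the directions of $\Alb(Y)$ which are lost in $B$ are swept out by automorphisms of $Y$. The dimension count in it is modelled on the one in \cite{PS11}.

\begin{lem}\label{lem_sweep}
The homomorphisms $\tau_X$ and $\tau_Y$ restrict to isogenies $A_X\to K_X$ and $A_Y\to K_Y$. The abelian varieties $K_X$ and $K_Y$ are isogenous, and
$$a_X(X)=r_X^{-1}(W),\qquad a_Y(Y)=r_Y^{-1}(W).$$
\end{lem}

\begin{proof}
Let $\alpha\in\Pic^0(X)$ and write $\varphi(1,\alpha)=(h,\beta)$. Choose $(x,y)\in Z$. Since $\alpha\otimes\cO_x\cong\cO_x$, Theorem~\ref{thm_rouquier} gives
$$\Phi(\cO_x)\cong h_*(\beta\otimes\Phi(\cO_x)).$$
So $h$ preserves the support of $\Phi(\cO_x)$, and $(x,hy)\in Z$. By Lemma~\ref{lem_base} we get $\pi_Y(hy)=\pi_X(x)=\pi_Y(y)$, which says that $r_Y(\tau_Y(h))=0$. Thus $\tau_Y(A_Y)\subset K_Y$.

By Theorem~\ref{thm_nm}, $\tau_Y$ has finite kernel on $A_Y$. Hence
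$$q(X)-\dim B=\dim A_Y\leq\dim K_Y=q(Y)-\dim B.$$
By symmetry the opposite inequality holds too. So $A_Y\to K_Y$ is an isogeny, and so is $A_X\to K_X$. Moreover $A_Y$ is isogenous to $\Pic^0(X)/P_X$, the dual of $K_X$. Hence $K_Y$ is isogenous to $K_X$.

Finally, $a_Y(Y)$ is invariant under translation by $\tau_Y(A_Y)=\ker r_Y$, and its image in $B$ is $W$. So it equals $r_Y^{-1}(W)$. The same argument applies to $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_albanese}(1)]
Put $K=K_X$. By Lemma~\ref{lem_sweep} and Poincar\'e's reducibility theorem, there are homomorphisms $s_X\colon\Alb(X)\to K$ and $s_Y\colon\Alb(Y)\to K$ whose restrictions to $K_X$ and $K_Y$ are isogenies. Then
$$\psi_X=(r_X,s_X),\qquad\psi_Y=(r_Y,s_Y)$$
are isogenies onto $Q=B\times K$. Take $V=W\times K$ and apply Lemma~\ref{lem_sweep}.
\end{proof}

We turn to the fibres. For $w\in W$, put $X_w=\pi_X^{-1}(w)$ and $Y_w=\pi_Y^{-1}(w)$. By Lemma~\ref{lem_base} these two sets have the same preimage in $Z$. By Lemma~\ref{lem_support}, this preimage maps properly onto each of them with connected fibres. This gives a bijection $F\leftrightarrow F'$ between the connected components of $X_w$ and those of $Y_w$. Since
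$$\Supp\Phi(M)\subset p_Y\bigl(Z\cap p_X^{-1}(\Supp M)\bigr),$$
and similarly for $\Phi^{-1}$, the functor $\Phi$ identifies the objects supported on $F$ with the objects supported on $F'$.

An element of $A_Y$ with a fixed point lies in the finite group $A_Y\cap\ker\tau_Y$. So the points of $Y$ with nontrivial stabilizer in $A_Y$ form a proper closed subset. Its intersection with a general $Y_w$ is empty or has dimension less than $\dim Y-\dim W$. The same holds for $X$. By this and generic smoothness, all $w$ in a dense open subset of $W$ satisfy the following condition:
\begin{itemize}
\item[$(*)$] $X_w$ and $Y_w$ are smooth, and each of their components contains a point whose stabilizer in $A_X$, respectively $A_Y$, is trivial.
\end{itemize}
Fix such a $w$ and corresponding components $F$ and $F'$. Define
$$H_F=\ker\bigl(\Pic^0(X)\to\Pic(F)\bigr),\qquad H_{F'}=\ker\bigl(\Pic^0(Y)\to\Pic(F')\bigr).$$
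These groups contain $P_X$ and $P_Y$ respectively.

\begin{lem}\label{lem_index}
Every fibre of $a_X\colon F\to r_X^{-1}(w)$ has exactly $[H_F:P_X]$ connected components. In particular this index is finite. The same holds for $F'$.
\end{lem}

\begin{proof}
The group $A_X$ preserves $X_w$. Being connected, it preserves $F$. By Lemma~\ref{lem_sweep} it acts transitively, with finite stabilizers, on the $K_X$-torsor $r_X^{-1}(w)$. It also acts on the middle term of the Stein factorization
$$F\longrightarrow\overline F\longrightarrow r_X^{-1}(w).$$
An orbit in the irreducible variety $\overline F$ is closed and has full dimension, so $\overline F$ is a single orbit. Thus, after a choice of origins, the second map is an isogeny $\overline F\to K_X$.

The number we want is the degree of this isogeny. It equals the order of the kernel of the dual isogeny
$$\Pic^0(X)/P_X=\Pic^0(K_X)\longrightarrow\Pic^0(\overline F).$$
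By the projection formula, $\Pic(\overline F)\to\Pic(F)$ is injective. So this kernel is $H_F/P_X$.
\end{proof}

\begin{lem}\label{lem_kernels}
We have $\varphi(\{1\}\times H_F)=\{1\}\times H_{F'}$.
\end{lem}

\begin{proof}
By symmetry it is enough to prove the inclusion $\subset$. The group $P_X$ is divisible and has finite index in $H_F$. So $H_F$ is generated by $P_X$ and torsion elements. Since $\varphi$ maps $P_X$ to $P_Y\subset H_{F'}$, we only need to consider an element $\alpha\in H_F$ of finite order $k$.

The line bundle $\alpha$ comes from an \'etale $\mu_k$-torsor on $X$. This torsor is trivial on $F$, because $\alpha|_F$ is trivial and $H^0(F,\cO_F^*)=\bC^*$ is divisible. Being \'etale, it is trivial on every infinitesimal neighbourhood of $F$, and hence so is $\alpha$. Every object $M\in D^b(X)$ supported on $F$ is the pushforward of an object on such a neighbourhood \cite[Lemma 7.40]{Rou08}. So $\alpha\otimes M\cong M$.

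Write $\varphi(1,\alpha)=(h,\beta)$, where $h\in A_Y$. Applying $\Phi$, we get
$$h_*(\beta\otimes M')\cong M'$$
for every $M'\in D^b(Y)$ supported on $F'$. Taking $M'=\cO_y$ for $y\in F'$ shows that $h$ fixes $F'$ pointwise. So $h=1$ by $(*)$. Taking $M'=\cO_{F'}$ now shows that $\beta\in H_{F'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_albanese}(2)]
Let $w$ satisfy $(*)$. By Lemma~\ref{lem_index}, the fibre of $a_X$ over any point of $r_X^{-1}(w)$ has $\sum_F[H_F:P_X]$ connected components, where $F$ runs over the components of $X_w$. The corresponding number for $Y$ is $\sum_{F'}[H_{F'}:P_Y]$. By Lemma~\ref{lem_kernels}, the two sums agree term by term.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_albanese}]
Part (1) is immediate from Theorem~\ref{thm_albanese}.

For (2), consider $j_X=\psi_X\circ a_X\colon X\to Q$. It induces an isomorphism on $H^1(-,\bQ)$. So the subalgebra generated by $H^1(X,\bQ)$ is $H^*(Q,\bQ)/\ker j_X^*$. Let $\widetilde V\to V$ be a projective resolution. Choose a smooth projective birational model $\widetilde X\to X$ on which $j_X$ lifts to a surjective morphism $\widetilde X\to\widetilde V$. Pullback in rational cohomology along a surjective morphism of smooth projective varieties is injective. Applying this to both maps from $\widetilde X$ gives
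$$\ker j_X^*=\ker\bigl(H^*(Q,\bQ)\to H^*(\widetilde V,\bQ)\bigr).$$
The right hand side is the same for $X$ and $Y$, which proves (2).

Smooth projective varieties are formal over $\bQ$ \cite{DGMS75,Sul77}. So the Malcev completion of $\pi_1(X)$ is determined by $H^1(X,\bQ)$ and the kernel of $\bigwedge^2H^1(X,\bQ)\to H^2(X,\bQ)$. Thus (3) follows from (2).
\end{proof}

\section{Calabi--Yau categories from ternary codes}\label{sec_cy}
Let $n=3d$ with $d\geq2$, let $f=x_1^3+\dots+x_n^3$, and let $\zeta=e^{2\pi i/3}$. We write $\langle-,-\rangle$ for the standard bilinear form on $\bF_3^n$. For $I\subset\{1,\dots,n\}$, let $\one_I\in\bF_3^n$ be the characteristic vector of $I$, and let $\one=(1,\dots,1)$. The \emph{weight} of a vector $v$ is the cardinality of its support $\supp v$.

\begin{defn}
A \emph{twisted code} is a pair $(L,b)$, where $L\subset\bF_3^n$ is a subspace with $\one\in L\subset\one^\perp$, and $b$ is an alternating bilinear form on $L$ with $b(\one,-)=0$.
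\end{defn}

Given $(L,b)$, choose a complement $L_0$ of $\bF_3\one$ in $L$. Let $\Gamma$ be the set $\bF_3\times L_0$ with the group law
$$(s,h)(s',h')=(s+s'-b(h,h'),\,h+h').$$
This is a central extension of $L_0$ by the subgroup $\Sigma=\bF_3\times\{0\}$, with commutator $-2b=b$. Let $G=\bC^*\times\Gamma$ act on $\bA^n$ by
$$(\lambda,s,h)\cdot(x_1,\dots,x_n)=(\lambda\zeta^{h_1}x_1,\dots,\lambda\zeta^{h_n}x_n).$$
The central subgroup $\Sigma$ acts trivially on $\bA^n$ and lies in $\ker\chi$. So there is a completely orthogonal decomposition
$$\MF(G,f)=\cM_0\oplus\cM_1\oplus\cM_2,$$
where $s\in\Sigma$ acts on the objects of $\cM_j$ by $\zeta^{js}$. We define $\cA(L,b)=\cM_1$.

\begin{thm}\label{thm_count}
The category $\cA(L,b)$ is a connected Calabi--Yau category of dimension $d$. The dimension of $\HH^t(\cA(L,b))$ is the number of pairs $(v,I)$, with $v\in L$ and $I\subset\{1,\dots,n\}\setminus\supp v$, such that
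\begin{equation}\label{eq_count}
|\supp v|+2|I|=3t,\qquad \langle\one_{\supp v}-\one_I,h\rangle=b(v,h)\quad\text{for all }h\in L.
\end{equation}
\end{thm}

\begin{proof}
Since $L\subset\one^\perp$, the determinant of the action of $G$ on $\bA^n$ is $\lambda^n=\chi^d$. Thus tensoring with $\omega_{\bA^n}$ is the shift $[-2d]$. By Proposition~\ref{prop_geometric}, $\MF(G,f)$ is a Calabi--Yau category of dimension $n-2d=d$, and so is its orthogonal summand $\cM_1$.

Let $N_t(b)$ be the number of solutions of \eqref{eq_count}. We apply Theorem~\ref{thm_bfk}. The group $\ker\chi=\mu_3\times\Gamma$ is a central extension of $L$ by $\Sigma$ with commutator $b$. Fix $v\in L$ and put $T=\supp v$. The three lifts $g$ of $v$ act on $\bA^n$ by the same matrix $\mathrm{diag}(\zeta^{v_i})$. For each of them, $\Jac(f_g)\otimes\det N_g$ has the basis
$$e_I=\prod_{i\in I}x_i\otimes\bigwedge_{i\in T}\frac{\partial}{\partial x_i},\qquad I\cap T=\emptyset.$$
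The vector $e_I$ transforms under $\bC^*$ like $f^u$ exactly when $|I|-|T|=3u$. It then lies in degree
$$t=|T|+2u=\frac{|T|+2|I|}{3}.$$
An element $(s,h)\in\Gamma$ which centralizes $g$ multiplies $e_I$ by $\zeta^{\langle\one_T-\one_I,h\rangle}$.

There are two cases. If $b(v,-)=0$, the three lifts of $v$ are central. Then $e_I$ contributes three invariants if the linear form $\langle\one_T-\one_I,-\rangle$ vanishes on $L_0$, and none otherwise. If $b(v,-)\neq0$, the three lifts form one conjugacy class, whose centralizer in $\Gamma$ is given by $b(v,h)=0$. Then $e_I$ contributes one invariant if $\langle\one_T-\one_I,-\rangle$ is a multiple of $b(v,-)$ on $L_0$, and none otherwise.

In both cases the contribution is the number of $j\in\bF_3$ such that
$$\langle\one_T-\one_I,-\rangle=j\,b(v,-)\quad\text{on }L_0.$$
Both sides vanish on $\one$, because $|T|\equiv|I|\pmod 3$. So we may replace $L_0$ by $L$, and we obtain
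\begin{equation}\label{eq_total}
\sum_{j=0}^2\dim\HH^t(\cM_j)=N_t(0)+N_t(b)+N_t(-b).
\end{equation}

It remains to separate the three summands. We have $\cM_0=\MF(G/\Sigma,f)$, and the same computation for the abelian group $G/\Sigma$ gives $\dim\HH^t(\cM_0)=N_t(0)$. The dual of a factorization of $f$ is a factorization of $-f$, and the substitution $x\mapsto-x$ turns it back into a factorization of $f$. This inverts the character of $\Sigma$, so $\cM_2\simeq\cM_1^{\mathrm{op}}$. Hence $\cM_1$ and $\cM_2$ have the same Hochschild cohomology. Finally, the bijection $(v,I)\mapsto(-v,I)$ shows that $N_t(-b)=N_t(b)$. Thus \eqref{eq_total} gives $\dim\HH^t(\cM_1)=N_t(b)$.

For $t<0$ the system \eqref{eq_count} has no solution, and for $t=0$ its only solution is $(0,\emptyset)$. So $\cM_1$ is connected.
\end{proof}

\begin{cor}\label{cor_hh1}
The dimension of $\HH^1(\cA(L,b))$ is the number of vectors $v\in L$ of weight three such that
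\begin{equation}\label{eq_good}
b(v,h)=\sum_{i\in\supp v}h_i\qquad\text{for all }h\in L.
\end{equation}
\end{cor}

\begin{proof}
For $t=1$, the pair $(|\supp v|,|I|)$ is $(3,0)$ or $(1,1)$. The second case does not occur, because $\one^\perp$ contains no vector of weight one.
\end{proof}

We call a vector of weight three \emph{good} if it satisfies \eqref{eq_good}. The right hand side of \eqref{eq_good} is the same for $v$ and $-v$, while the left hand side changes sign. So the number of good vectors is even when $b=0$, but need not be even in general.

\begin{lem}\label{lem_one}
For every $d\geq3$ there is a twisted code of length $3d$ with exactly one good vector.
\end{lem}

\begin{proof}
Let $L$ be spanned by $\one$ and
$$v=(1,1,1,\ 0,0,0,0,\ 0,\dots,0),\qquad v'=(1,0,0,\ 1,1,1,2,\ 0,\dots,0).$$
Both vectors lie in $\one^\perp$. Define $b$ by $b(\one,-)=0$ and $b(v,v')=1$.

Consider a vector $c_0\one+c_1v+c_2v'$. Suppose that $c_2\neq0$. Its first three coordinates are not all equal, so one of them is nonzero. Its other coordinates take three distinct values, with multiplicities $3$, $1$ and $n-7$. As $n\geq9$, at least three of these are nonzero. So the weight is at least four. If $c_2=0$ and $c_0\neq0$, the weight is at least $n-3\geq6$. Hence the only vectors of weight three are $\pm v$.

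The form $h\mapsto h_1+h_2+h_3$ takes the values $0,0,1$ on $\one,v,v'$, and $b(\pm v,-)$ takes the values $0,0,\pm1$. So $v$ is good and $-v$ is not.
\end{proof}

\begin{lem}\label{lem_three_four}
There are twisted codes of length $9$ with exactly three and with exactly four good vectors.
\end{lem}

\begin{proof}
Identify $\bF_3^9$ with the space of functions on the plane $\bF_3^2$, with coordinates $y,z$. Put
$$L_3=\mathrm{span}(1,y,y^2,z,z^2),\qquad L_4=\mathrm{span}(1,y,y^2,z^2).$$
The space $L_3$ consists of all functions $\mu(y)+\nu(z)$. The values of such a function sum to zero, so $L_3\subset\one^\perp$. Define an alternating form on $L_3$ by
$$b(y^2,z^2)=b(z,z^2)=1,$$
with $b=0$ on all other unordered pairs of basis vectors. Restrict it to $L_4$.

A vector of weight three in $\one^\perp$ has its three nonzero entries equal, so it is $\pm\one_T$. If $\mu$ and $\nu$ are both nonconstant, then $\mu(y)+\nu(z)$ takes all three values in $\bF_3$. So the vectors of weight three in $L_3$ are $\pm c_i$ and $\pm\ell_i$ for $i\in\bF_3$, where
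$$c_i=1-(y-i)^2,\qquad \ell_i=1-(z-i)^2.$$
Those in $L_4$ are $\pm c_0,\pm c_1,\pm c_2$ and $\pm\ell_0$.

Let $h=k_0+k_1y+k_2y^2+k_3z+k_4z^2$. The sum of $h$ over the line $y=i$ is $-k_4$, and its sum over the line $z=i$ is $-k_2$. On the other hand,
$$b(c_i,h)=-k_4,\qquad b(\ell_i,h)=k_2+k_3+2ik_4.$$
Thus in both codes each $c_i$ is good and no $-c_i$ is good. In $L_3$, the choice $h=z$ shows that none of the $\pm\ell_i$ is good. In $L_4$ we have $k_3=0$, so $-\ell_0$ is good and $\ell_0$ is not. Hence $L_3$ has three good vectors and $L_4$ has four.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_cy}]
Let $E$ be an elliptic curve. If $\cA$ is admissible in $D^b(X)$, then $\cA\otimes D^b(E)$ is admissible in $D^b(X\times E)$. By the K\"unneth formula, this operation preserves connected Calabi--Yau categories. It raises their dimension by one and $\dim\HH^1$ by two. So if a pair $(d,m)$ is realized, then so is $(d+j,m+2j)$ for all $j\geq0$.

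A smooth hypersurface of degree $e+2$ in $\mathbb{P}^{e+1}$ realizes $(e,0)$ for $e\geq2$. This gives all even $m\leq2d-4$. By Corollary~\ref{cor_hh1} and Lemma~\ref{lem_one}, the pair $(e,1)$ is realized for $e\geq3$. This gives all odd $m\leq2d-5$. By Lemma~\ref{lem_three_four}, the pairs $(3,3)$ and $(3,4)$ are realized. This gives $m=2d-3$ and $m=2d-2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_cy}]
Take $\cA$ as in Theorem~\ref{thm_cy} with $m$ odd. For a Calabi--Yau category of dimension $d$ we have $\HH^1(\cA)\cong\HH_{1-d}(\cA)$; see \cite[Section 5]{Kuz19}. If \eqref{eq_diamond} held, then $h^{d-1,0}=h^{0,d-1}=h^{d,1}$, and so
$$m=h^{d-1,0}+h^{d,1}=2h^{d,1}.$$
This is a contradiction. The last assertion holds because the first Betti number of a compact K\"ahler manifold is even.
\end{proof}

\begin{rem}
The two main theorems concern the same group. For a variety, $\Pic^0(X)$ is a distinguished subgroup of the identity component of the autoequivalence group, and Section~\ref{sec_albanese} compares the subgroups given by two Fourier--Mukai partners. When $\omega_X$ is trivial, this subgroup has exactly half the dimension of $\HH^1(X)$. For the categories of Theorem~\ref{thm_cy} with $m$ odd, no subgroup of half the dimension can exist. We make no claim about Question~\ref{q_cy} for $d\leq2$.
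\end{rem}

\end{document}
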